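\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Sharp stability threshold for Hertzian solitary waves]
{Sharp stability threshold for solitary waves in Fermi--Pasta--Ulam
lattices with Hertzian potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study compression solitary waves in Fermi--Pasta--Ulam lattices with a
homogeneous force of order $\alpha>1$ and no precompression. Perturbations are
measured by their sum of squares, with a weight $n^s$ ahead of the wave. For
every $\alpha>1$ and every $s\ge0$ we decide whether the wave is nonlinearly
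stable. In the Hertzian chain it is orbitally and asymptotically stable if
$s>(3\alpha+1)/(\alpha+3)$ or $s\ge2$, and orbitally unstable otherwise. For
spherical beads the threshold is $11/9$. For the symmetrized potential the
first condition becomes $s>(\alpha-1)/2$. In particular, these waves are
unstable in $\ell^2$: arbitrarily small perturbations of finitely many
velocities slow them down by a fixed amount.
\end{abstract}

\maketitle

\section{Introduction}

An impact on a row of touching elastic beads is carried away by narrow
compression pulses \cite{Ne}. The standard model is the Fermi--Pasta--Ulam
(FPU) lattice
\begin{equation}\label{fpu}
\dot r_n=v_{n-1}-v_n,\qquad \dot v_n=f(r_n)-f(r_{n+1}),\qquad n\in\Z,
\end{equation}
where $v_n$ is the velocity of the $n$th bead and $r_n$ is its overlap with
the previous one. The force $f=V'$ derives from the Hertzian potential or from
its symmetrized version,
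\[
\text{(H)}\quad V(r)=\frac{\max(r,0)^{\alpha+1}}{\alpha+1},\qquad\qquad
\text{(S)}\quad V(r)=\frac{|r|^{\alpha+1}}{\alpha+1},
\]
with $\alpha>1$. Spheres correspond to (H) with $\alpha=3/2$. A compression
solitary wave $r_n=R(n-t)$ is a nonzero solution $R\ge0$ of
\begin{equation}\label{profile}
R''(\xi)=F(\xi+1)-2F(\xi)+F(\xi-1),\qquad F=R^\alpha,\qquad R(\pm\infty)=0 .
\end{equation}
Such profiles exist for every $\alpha>1$ \cite{FW,SK} and decay doubly
exponentially \cite{EP}.

Much is known about stability when the lattice has a positive sound speed.
Friesecke and Pego \cite{FP} proved the asymptotic stability of small solitary
waves under exponentially localized perturbations. Their theory was applied to
Toda solitons in \cite{MP} and to high-energy waves for singular potentials in
\cite{HM}. Mizumachi \cite{Mi} removed the localization assumption, so that
small FPU waves and Toda solitons are stable in $\ell^2$.

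These results do not cover (H) or (S), where the sound speed vanishes. For
$\alpha\to1^+$, James and Pelinovsky \cite{JP} formally reduced (\ref{fpu}) to
the logarithmic KdV equation (see also \cite{Ch}) and proved the linear
orbital stability of its Gaussian solitary waves. They observed stable pulses
in the lattice numerically, and left the dynamical stability of the lattice
waves as an open problem. Carles and Pelinovsky \cite{CP} then constructed
global weak solutions of the log-KdV equation and obtained a conditional
orbital stability result. The linearized log-KdV flow was analyzed further in
\cite{Pe}, and the reduction was justified under precompression in \cite{DP}.

In this paper we solve the stability problem on the lattice itself, for all
$\alpha>1$. The answer depends on how fast the perturbation decays ahead of
the wave, and we find the exact rate.

We arrange the unknowns in one sequence indexed by $j\in\frac12\Z$, with
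$z_n=r_n$ and $z_{n+1/2}=v_n$. The letter $n$ always denotes an integer, and
$j_\pm=j\pm\frac12$. Let $h_j=V$ for integer $j$ and $h_j(v)=v^2/2$ otherwise.
Then (\ref{fpu}) becomes
\[
\dot z=JH'(z),\qquad H(z)=\sum_jh_j(z_j),\qquad (Jg)_j=g_{j_-}-g_{j_+}.
\]
The energy $H$ is conserved and bounds $f'(r_n)$, so the flow is global in
$\ell^2$. Fix any profile (\ref{profile}) and put $W=\cA F$, where
$\cA F(\xi)=\int_{\xi-1/2}^{\xi+1/2}F$. For $c>0$ and $\gamma\in\R$ define
\[
(U_{c,\gamma})_n=c^{\frac2{\alpha-1}}R(n-\gamma),\qquad
(U_{c,\gamma})_{n+1/2}=c^{\frac{\alpha+1}{\alpha-1}}W(n+\tfrac12-\gamma).
\]
Then $U_{c,ct}$ solves (\ref{fpu}), and its energy is
$\cE(c)=\cE(1)c^{2(\alpha+1)/(\alpha-1)}$. By scaling it suffices to study
$c=1$. We use the norms
\[
\|y\|_{X_s}^2=\sum_j(1+\max(j,0))^sy_j^2,\qquad
|y|_\gamma^2=\sum_je^{-2|j-\gamma|}y_j^2,
\]
so that $X_0=\ell^2$, and the exponent
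\[
s_\alpha=\frac{3\alpha+1}{\alpha+3}\ \text{ for (H)},\qquad
s_\alpha=\frac{\alpha-1}{2}\ \text{ for (S)}.
\]
In both cases $s_\alpha<2$ exactly when $\alpha<5$.

\begin{theorem}\label{main}
Let $\alpha>1$ and $s\ge0$, and let $z$ solve (\ref{fpu}) with
$z(0)=U_{1,0}+y^0$.

{\rm(i)} Suppose that $s>s_\alpha$ or $s\ge2$. There are
$\delta,\theta,C>0$ such that, if $\|y^0\|_{X_s}\le\delta$, then for some
$C^1$ function $\gamma$ and all $t\ge0$,
\[
H(z(t)-U_{1,\gamma(t)})+|z(t)-U_{1,\gamma(t)}|_{\gamma(t)}
+|\dot\gamma(t)-1|\le C\|y^0\|_{X_s}^{\theta}.
\]
Moreover, there is $c_+>0$ such that
\begin{equation}\label{conv}
\dot\gamma(t)\to c_+,\qquad |z(t)-U_{c_+,\gamma(t)}|_{\gamma(t)}\to0
\qquad(t\to+\infty).
\end{equation}

{\rm(ii)} Suppose that $s\le s_\alpha$ and $s<2$. There is $\eta>0$ with the
following property. There are perturbations $y^0$ of finitely many velocities,
arbitrarily small in $X_s$, for which (\ref{conv}) holds with $c_+\le1-\eta$,
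and
\begin{equation}\label{far}
\liminf_{t\to+\infty}\ \inf_{\gamma\in\R}\ \sup_n
|v_n(t)-W(n+\tfrac12-\gamma)|\ge\eta .
\end{equation}
\end{theorem}

Part (ii) always includes $s=0$. Thus the $\ell^2$ stability proved in
\cite{Mi} fails at zero sound speed, however close $\alpha$ is to $1$. The
reason is that the energy does not control $\sum r_n^2$. Tiny velocities far
ahead have time to build up strains, or to open gaps, before the wave arrives.
The wave then loses an energy of order $\sum r_n^2$ in crossing them, and this
can be much larger than the energy of the perturbation. For the influence of
pre-existing gaps in experiments, see \cite{Lin}.

Section \ref{shape} shows that every profile is log-concave, with a
quantitative bound. Section \ref{lin} uses this bound to prove linear decay in
an exponentially weighted space, and shows that static strains make the wave
radiate. Section \ref{stab} estimates the strain met by the wave and proves
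part (i). Section \ref{inst} proves part (ii), and section \ref{disc} lists
open questions. The weighted spaces and orthogonality conditions come from
\cite{FP}. From \cite{Mi} we take the idea of subtracting the solution issued
from $y^0$ and controlling it by a monotonicity formula, in the spirit of
\cite{MM}.

Constants may depend on $\alpha$, $s$ and $R$. A function of $\xi$ is called
\emph{localized} if it is $O(e^{-M|\xi|})$ for every $M$. We use the same word
for sequences, with $\xi=j-\gamma$.

\section{\label{shape}Shape of the solitary waves}

\subsection{Log-concavity}

Let $\Lambda(\xi)=\max(1-|\xi|,0)$, so that $\cA^2F=\Lambda*F$. By
(\ref{profile}), $R-\Lambda*F$ is affine and tends to $0$. Hence
$R=\Lambda*F=\cA W$. A zero of $R$ would force $R=0$ within distance $1$, and
then everywhere. So $R$ is positive and smooth. It is localized, because
$\sup_{|\xi|\ge x+1}R\le(\sup_{|\xi|\ge x}R)^\alpha$. Set
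\[
q=\alpha R^{\alpha-1},\qquad L=-R'/R,\qquad W_\pm(\xi)=W(\xi\pm\tfrac12),
\qquad \cL\rho=\rho-\Lambda*(q\rho).
\]
Note that $LR=W_--W_+$. The operator $1-\cL$ is compact and self-adjoint on
$L^2(q\,d\xi)$, whose scalar product we write $(\cdot,\cdot)$, and
$\cL R=(1-\alpha)R$.

\begin{lemma}\label{logc}
We have $\cL\ge0$ on $R^\perp$. Moreover $L'>0$ and
$|L(\xi)|\le Ce^{C|\xi|}$.
\end{lemma}

\begin{proof}
Let $\Lambda*(q\rho)=\mu\rho$ with $\mu>0$. Then $\rho$ and $\rho'$ are
bounded and continuous. Put $\psi=\rho/R$, so that
$\mu\rho=\alpha\Lambda*(F\psi)$. We get
\begin{align*}
\mu R^2\psi'(\xi)
&=\alpha\iint\Lambda(\xi-x)\Lambda'(\xi-x')F(x)F(x')
(\psi(x')-\psi(x))\,dx\,dx'\\
&=\alpha\int k(\xi,\eta)\psi'(\eta)\,d\eta,
\end{align*}
where
\[
k(\xi,\eta)=\iint_{x<\eta<x'}
[\Lambda(\xi-x)\Lambda'(\xi-x')-\Lambda'(\xi-x)\Lambda(\xi-x')]F(x)F(x').
\]
Since $\ln\Lambda$ is strictly concave on $(-1,1)$, $k$ is positive for
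$|\xi-\eta|<1$. It vanishes otherwise. With
$R_\eta=\Lambda*(F1_{(-\infty,\eta)})$ we have $k=R_\eta R'-R_\eta'R$, and so
\[
\int q(\xi)k(\xi,\eta)\,d\xi=(\alpha+1)\int R_\eta F'
=(\alpha+1)\int_{-\infty}^\eta FR'=R^{\alpha+1}(\eta).
\]
It follows that
$\mu\int R^{\alpha+1}|\psi'|\le\int R^{\alpha+1}|\psi'|<\infty$. Thus
$\mu\le1$ unless $\rho$ is a multiple of $R$, which is the first claim.

For $\rho=-R'$ we have $\mu=1$ and $\psi=L$, and the last inequality is an
equality. Hence $L'$ does not change sign on any interval $(\xi-1,\xi+1)$.
If $L'(\eta)>0$, the integral equation then gives $L'>0$ on
$(\eta-1,\eta+1)$, and by iteration on $\R$. Such an $\eta$ exists since
$R(\pm\infty)=0$.

Finally let $\xi$ be large, so that $F$ decreases on $[\xi-1,\infty)$, and let
$\delta=1/(4+\alpha L(\xi-\frac12))$. For $0\le x\le\delta$ we have
$F(\xi-1+x)\le eF(\xi-1+x+\delta)$. Therefore
\[
LR\le W_-\le(1+e)\int_\delta^1F(\xi-1+x)\,dx\le(1+e)R/\delta .
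\]
So $L(\xi)\le C(1+L(\xi-\frac12))$, and $L$ grows at most exponentially.
Reflection gives the bound at $-\infty$.
\end{proof}

\subsection{A quantitative bound}

Let $L_\pm=-W_\pm'/W_\pm$. These are the $F$-weighted means of $\alpha L$ over
$[\xi,\xi+1]$ and $[\xi-1,\xi]$ respectively. Hence $L_-<\alpha L<L_+$. We
need more than this on one side.

\begin{lemma}\label{curv}
$L_+-\alpha L\ge(\alpha-1)W_+/(2R)$ on $\R$.
\end{lemma}

\begin{proof}
Write $V=V(R(\xi))=FR/(\alpha+1)$. We have
\[
V=\iint_{x<\xi<x'<x+1}F(x)F(x')\,dx\,dx',
\]
because both sides vanish at infinity and have derivative $F(W_+-W_-)$. The
domain is one half of the square $(\xi-1,\xi)\times(\xi,\xi+1)$. The map
$(x,x')\mapsto(x'-1,x+1)$ sends the other half onto it, and increases the
integrand by log-concavity. Log-concavity also gives
$F(\xi+x)F(\xi+x')\ge F(\xi+1)F(\xi+x+x'-1)$ for $x,x'\in[0,1]$, and a
reflected inequality. Integrating, we obtain
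\[
W_-W_+\le2V,\qquad W_\pm^2\ge R\,F(\xi\pm1).
\]
Consequently
\begin{equation}\label{two}
\pm RW_\pm(L_\pm-L)=FR-W_-W_++W_\pm^2-R\,F(\xi\pm1)\ge(\alpha-1)V .
\end{equation}
If $W_-\le W_+$, we use (\ref{two}) and $V\ge W_-W_+/2$ to get
\[
L_+-\alpha L=(L_+-L)+(\alpha-1)\frac{W_+-W_-}{R}
\ge(\alpha-1)\frac{W_+-W_-/2}{R},
\]
which suffices. If $W_->W_+$, then $L>0$ and $R$ decreases on $[\xi,\infty)$.
The sum of the two inequalities (\ref{two}) is $R^2L'\ge2(\alpha-1)V$. Hence
$L'(x)\ge2\frac{\alpha-1}{\alpha+1}F(x)/R(\xi)$ for $x\ge\xi$, and
\[
L_+-\alpha L=\frac{\alpha}{W_+}\int_\xi^{\xi+1}F(x')\int_\xi^{x'}L'(x)\,dx\,dx'
\ge\frac{\alpha(\alpha-1)}{\alpha+1}\,\frac{W_+}{R}.
\]
This suffices too, since $\alpha/(\alpha+1)>1/2$.
\end{proof}

\section{\label{lin}The linearized lattice}

\subsection{Neutral modes}

Let $\mathsf q(t)$ be the diagonal operator with entries $q(n-t)$ at integer
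sites and $0$ elsewhere. Let $Q_0$ be the projection on half-integer sites and
$Q=Q_0+\mathsf q$. The linearization at $U_{1,t}$ is
\begin{equation}\label{le}
\dot w=JQ(t)w .
\end{equation}
We denote its propagator by $S(t,t')$ and work in the space $\cX$ with the
equivalent norms $\|w\|_t^2=\sum_je^{2(j-t)}|w_j|^2$. The $\ell^2$ pairing is
written $\langle\cdot,\cdot\rangle$. Define
\[
A_1=\partial_\gamma U_{1,t},\quad A_2=\partial_cU_{c,t}|_{c=1},\quad
B_1=b=H'(U_{1,t}),\quad (B_2)_j=-\sum_{k\ge0}(A_2)_{j_--k}.
\]
The entries of $b$ are $F(j-t)$ and $W(j-t)$, and are positive. The sequence
$B_2$ is bounded and is localized on the left, so it acts on $\cX$. We have
$JB_i=A_i$, and $A_1$ and $A_2+tA_1$ solve (\ref{le}). Hence
\begin{equation}\label{adj}
\dot B_1=QJB_1,\qquad \dot B_2=QJB_2-B_1 .
\end{equation}
Also $\langle A_1,B_1\rangle=0$ and
$\langle A_2,B_1\rangle=-\langle A_1,B_2\rangle=\cE'(1)>0$. So $\cX$ is the
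direct sum of $\operatorname{span}(A_1,A_2)$ and
\[
\cY(t)=\{w\in\cX:\ \langle w,B_1(t)\rangle=\langle w,B_2(t)\rangle=0\},
\]
and (\ref{le}) preserves this splitting. Let $\Pi(t)$ be the associated
projection on $\cY(t)$.

\subsection{Linear stability}

\begin{proposition}\label{decay}
There is $\nu\in(0,\frac12)$ such that
$\|S(t,t')w\|_t\le Ce^{-2\nu(t-t')}\|w\|_{t'}$ for $t\ge t'$ and
$w\in\cY(t')$.
\end{proposition}

The proof uses a Lyapunov function obtained by a Moutard-type transformation.
It is inspired by Martel's virial identity for generalized KdV equations
\cite{Ma}, whose weight is the logarithmic derivative of the soliton, and by
the linearized B\"acklund transformation of \cite{MP}.

\begin{proof}
\emph{Reduction to Floquet solutions.}
Let $(Tw)_j=w_{j+1}$. Equation (\ref{le}) is invariant under
$(j,t)\mapsto(j+1,t+1)$, so it suffices to show that $TS(1,0)$ has spectral
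radius less than $1$ on $\cY(0)$. Since $\mathsf q(t)$ is compact and
$(JQ_0)^2=0$, Duhamel's formula shows that $TS(1,0)$ is a compact perturbation
of $T(1+JQ_0)$. The latter has spectral radius $e^{-1}$. Outside that radius
the spectrum therefore consists of isolated eigenvalues. We must show that a
complex solution $w(t)\in\cY(t)$ with $w_{j+1}(t+1)=\mu w_j(t)$ and
$|\mu|\ge1$ vanishes.

\emph{The transformation.}
Let $g_j=\sum_{k\ge0}w_{j_++k}$, so that $Jg=w$ and $\dot g=Qw=QJg$. Put
\[
\beta_j=b_jb_{j_+},\qquad Y_j=g_jb_{j_+}-g_{j_+}b_j,\qquad
K_j=\sum_{i\in\frac12\Z,\ i\ge j}Y_i .
\]
Since $g$ and $b$ solve the same equation, $\dot Y_j=G_j-G_{j_+}$ with
$G_j=Q_j(g_{j_-}b_{j_+}-g_{j_+}b_{j_-})$. Thus $\dot K_j=G_j$, that is,
\begin{equation}\label{Keq}
\dot K_j=Q_jb_{j_-}b_{j_+}
\Big(\frac{K_{j_-}-K_j}{\beta_{j_-}}+\frac{K_j-K_{j_+}}{\beta_j}\Big).
\end{equation}

\emph{The weights.}
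Let $E_j=\sum_{i\le j}h_i((U_{1,t})_i)$ be the energy of the wave up to site
$j$. Then $\dot E_j=-\beta_j$ and $E_j=\int_t^\infty\beta_j$. Let
$\lambda_j=\dot b_j/b_j=Q_j(b_{j_-}-b_{j_+})/b_j$. At the sites $n_-,n,n_+$ its
values are $L_-,\alpha L,L_+$ evaluated at $n-t$. So $\lambda_j$ increases
strictly with $j$, and $|\lambda_j|\le Ce^{C|j-t|}$. In particular
$\beta_j/\beta_{j_-}=b_{j_+}/b_{j_-}$ increases with $t$, which gives
\[
M_j:=\frac{E_j}{\beta_j}-\frac{E_{j_-}}{\beta_{j_-}}>0 .
\]
We have $Q_j(E_j-E_{j_-})=\vartheta_jb_j^2$, where
$\vartheta_j=\frac{\alpha}{\alpha+1}$ at integer sites and
$\vartheta_j=\frac12$ otherwise. Hence
\begin{equation}\label{phi}
\varphi_j:=Q_jb_{j_-}b_{j_+}M_j
=\lambda_jE_{j_-}+\vartheta_j\beta_{j_-}=\lambda_jE_j+\vartheta_j\beta_j .
\end{equation}
We claim that
\[
\varphi_{j_+}-\varphi_j
=(\lambda_{j_+}-\lambda_j)E_j+(\vartheta_{j_+}-\vartheta_j)\beta_j>0 .
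\]
For half-integer $j$ both terms are positive. For integer $j$ the second term
is $-\frac{\alpha-1}{2(\alpha+1)}FW_+$, while $E_j>FR/(\alpha+1)$. The claim
then follows from Lemma \ref{curv}.

By (\ref{phi}),
\[
\frac{d}{dt}\frac{E_j}{\beta_j}
=-1+\vartheta_j+\vartheta_{j_+}-\frac{\varphi_j+\varphi_{j_+}}{\beta_j},
\]
and $\vartheta_j+\vartheta_{j_+}$ does not depend on $j$. We combine this with
(\ref{Keq}) and collect the terms with denominator $\beta_j$. The result is
\begin{equation}\label{lyap}
\frac{d}{dt}\sum_jM_j|K_j|^2
=-\sum_j\frac{\varphi_{j_+}-\varphi_j}{\beta_j}\,|Y_j|^2 .
\end{equation}
The sum on the left is multiplied by $|\mu|^2\ge1$ between $t=0$ and $t=1$.
Hence $Y=0$, so $g$ is proportional to $b$ and $w$ to $A_1$. Since
$w\in\cY$, we get $w=0$.

\emph{Convergence of the series.}
To justify (\ref{lyap}) it suffices, by (\ref{phi}), to show that
$(1+E_j/\beta_j)(|K_j|^2+|K_{j_+}|^2)$ is localized, uniformly for
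$0\le t\le1$. Since $|\mu|\ge1$, we have $|w_j|+|g_j|\le Ce^{t-j}$ for all
$t\le1$.

On the left, $E_j/\beta_j$ is bounded because $M_j>0$. Also
$\sum_jY_j=\langle w,b\rangle=0$, so $K_j=-\sum_{i<j}Y_i$ is localized there.

On the right, let $\xi=n-t$ be large and evaluate all profiles at $\xi$. The
function $q$ decreases on $[\xi,\infty)$ at least at a fixed exponential rate.
Integrating $\dot g_n=qw_n$ and then $\dot g_{n_+}=g_n-g_{n+1}$ from
$t=-\infty$ gives $|g_n|+|g_{n_+}|\le Cq$. Lemma \ref{logc} and the
monotonicity of the tails give
\[
R\le W_-\le F+LR\le e^{C\xi}R,\qquad e^{-C\xi}F\le W_+\le F .
\]
Moreover $R(\xi+1)\le F$, whence $F(\xi+1)\le qF$. It follows that
$|Y_n|\le CqF$ and $|Y_{n_-}|\le e^{C\xi}F$. Summing,
\[
|K_n|+|K_{n_+}|\le e^{C\xi}qF,\qquad |K_{n_-}|\le e^{C\xi}F .
\]
Since $\beta_n\ge e^{-C\xi}F^2$ and $\beta_{n_-}\ge RF$, the quantity to be
estimated is at most $e^{C\xi}q$ for $j=n$ and $j=n_-$. This is localized.
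\end{proof}

\subsection{The wake produced by a static strain}

Let $a=(a_n)$ be bounded, and extend it by zero to half-integer sites. It
represents a strain lying in the path of the wave. The linear response is
\[
w[a](t)=\int_{-\infty}^tS(t,t')\Pi(t')J\mathsf q(t')a\,dt' .
\]
We show that this response can leave the beads in motion.

\begin{proposition}\label{wake}
There is an exponentially decaying sequence $\kappa\ne0$ such that
$w[a]_{n_+}(n+D)\to(\kappa*a)_n$ as $D\to+\infty$, uniformly in $n$ and in
$\|a\|_{\ell^\infty}\le1$.
\end{proposition}

\begin{proof}
Write $\Pi J\mathsf qa=J\mathsf qa-k_1A_1-k_2A_2$ and
$c_1=-\langle a,b\rangle/\cE'(1)$. Pairing with $b$ gives $\dot c_1=k_2$. By
Proposition \ref{decay},
\begin{equation}\label{abar}
\|w[a](t)\|_t+|k_1(t)|+|c_1(t)|\le C\sum_n|a_n|e^{-\nu|t-n|}.
\end{equation}
Let $\gamma_1$ be a primitive of $k_1+c_1$. Then
$Z=a+w[a]+c_1A_2+\gamma_1A_1$ solves (\ref{le}), and $\langle Z,b\rangle=0$.
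Consider the impulse
\[
\int_\R q(n-t)Z_n\,dt
=\int_\R\big[q(n-t)(a+w[a]+c_1A_2)_n-(k_1+c_1)b_n\big]dt,
\]
where we used $QA_1=\dot b$. By (\ref{abar}) and translation invariance it
equals $(p*a)_n$ for an exponentially decaying sequence $p$. Now integrate
$\dot Z_{n_+}=(\mathsf qZ)_n-(\mathsf qZ)_{n+1}$ from $-\infty$ to $n+D$,
choosing $\gamma_1(n)=0$. Since $q$, $A_1$ and $A_2$ are localized, we obtain
the stated limit with $\kappa_n=p_n-p_{n+1}$. To prove $\kappa\ne0$ it is
enough to show that $\Gamma=\sum_np_n$ is positive.

Take $a_n\equiv1$. Then $\gamma_1(t)-\bar ct$ is $1$-periodic for some
$\bar c$. The entries of $Z-\bar ctA_1$ have the form $\rho(j-t)$ at integer
sites and $\upsilon(j-t)$ otherwise, where $\rho-1$ and $\upsilon$ are
$O(e^{-\xi})$. Integrating (\ref{le}) from $\xi=+\infty$ gives
\[
\upsilon+\bar cW=\cA(q\rho),\qquad \rho-1+\bar cR=\cA\upsilon .
\]
So $\rho$ is bounded and $\cL\rho=1-2\bar cR$. Put $I=\int F$ and
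$P=\int FR=\int W^2$. Then $(1,R)=\alpha I$, $(R,R)=\alpha P$, and
\[
\Gamma=\int q\rho+\bar c\int t\,\dot b_0\,dt=(1,\rho)-\bar cI .
\]
Averaging $\langle Z,b\rangle=0$ over a period gives
$\int(F\rho+W\upsilon)=0$, that is, $\alpha\bar cP=(\alpha+1)(R,\rho)$. Pairing
the equation for $\rho$ with $R$ gives
$(1-\alpha)(R,\rho)=\alpha I-2\alpha\bar cP$. Hence
\[
(R,\rho)=\frac{\alpha I}{\alpha+3},\qquad
\bar c=\frac{(\alpha+1)I}{(\alpha+3)P}.
\]
Let the subscript $\perp$ denote the projection on $R^\perp$. Then
$\cL\rho_\perp=1_\perp$ and
\begin{equation}\label{Gam}
\Gamma=(\rho_\perp,\cL\rho_\perp)-\frac{I^2}{(\alpha+3)P}.
\end{equation}
We bound the first term with the test function $\psi=\xi R'+R/(\alpha+1)$. It
satisfies $(\psi,R)=0$ and $(\psi,1)=-I/(\alpha+1)$. We have
\[
\cL(\xi R')=(\xi\Lambda)'*F=2R-W_--W_+ .
\]
Pairing this with $R$ yields $\int F(W_-+W_+)=\frac{\alpha+3}{\alpha+1}P$.
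Pairing it with $\psi$ and integrating by parts yields
\[
(\psi,\cL\psi)=\frac{\int F(W_-+W_+)}{\alpha+1}-\int F(\xi)F(\xi+1)\,d\xi
<\frac{\alpha+3}{(\alpha+1)^2}P .
\]
By Lemma \ref{logc} and the Cauchy--Schwarz inequality,
\[
\frac{I^2}{(\alpha+1)^2}=(\psi,\cL\rho_\perp)^2
\le(\psi,\cL\psi)(\rho_\perp,\cL\rho_\perp).
\]
With (\ref{Gam}) this gives $\Gamma>0$.
\end{proof}

\section{\label{stab}Nonlinear stability above the threshold}

\subsection{The strain met by the wave}

Let $y$ be the solution of (\ref{fpu}) with $y(0)=y^0$. We call it the
background, and measure it by
\[
\Omega(y)^2=\sup_\gamma\int_0^\infty|y(t)|_{\gamma(t)}^2\,dt .
\]
The supremum is over Lipschitz paths with $\gamma(0)=0$ and
$\frac12\le\dot\gamma\le2$. For dyadic $N=1,2,4,\dots$ let
\[
\tau_N=\sum_j\min\big(1,e^{\max(j,0)-N/8}\big)(y_j^0)^2 .
\]
For $s>0$ we have $\sum_NN^s\tau_N\le C\|y^0\|_{X_s}^2$. Set
$\theta_\alpha=\frac{\alpha+3}{2\alpha+2}$ for (H) and
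$\theta_\alpha=\frac2{\alpha+1}$ for (S). In both cases $\theta_\alpha<1$.

\begin{lemma}\label{back}
If $\|y^0\|_{\ell^2}$ is small, then
$\Omega(y)^2\le C\sum_N(N^{s_*}\tau_N)^\theta$, both for
$(s_*,\theta)=(2,1)$ and for $(s_*,\theta)=(s_\alpha,\theta_\alpha)$.
\end{lemma}

\begin{proof}
Let $\chi(x)=1/(1+e^{-x})$. The energy flux $H'(y)_jH'(y)_{j_+}$ is bounded by
$CH(y)^{\frac{\alpha-1}{2\alpha+2}}(h_j+h_{j_+})$, and $\chi'$ varies by a
bounded factor on unit intervals. So if $H(y)$ is small, summation by parts
gives, for any path with $\dot\gamma\ge\frac1{16}$,
\begin{equation}\label{mono}
\frac{d}{dt}\sum_j\chi(j-\gamma)h_j(y_j)
\le-\frac1{32}\sum_j\chi'(j-\gamma)h_j(y_j).
\end{equation}
Fix a path $\gamma$ as in the definition of $\Omega$. Let $I_1=[0,2]$ and
$I_N=[N,2N]$ for $N\ge2$. With $\varpi(x)=e^{-2|x|}$, write
\[
\{u\}_N=\int_{I_N}\sum_j\varpi(j-\gamma(t))u_j(t)\,dt .
\]
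Apply (\ref{mono}) to the path that goes linearly from $\gamma(N)/2$ to
$\gamma(N)$ during $[0,N]$ and then follows $\gamma$ (to $\gamma$ itself if
$N=1$). This gives $\{h(y)\}_N\le C\tau_N$. Let $y_j^\sharp=\max(y_j,0)$ at
integer sites in case (H), and $y^\sharp_j=|y_j|$ in all other cases. By
H\"older's inequality,
\begin{equation}\label{sharp}
\{(y^\sharp)^2\}_N\le CN^{\frac{\alpha-1}{\alpha+1}}\tau_N^{\frac2{\alpha+1}} .
\end{equation}
This is the bound with $(s_\alpha,\theta_\alpha)$ in case (S).

For half-integer $j$ let $x_j(t)=\int_0^ty_j$ be the displacement, so that
$d_n:=y_n-y_n^0=x_{n_-}-x_{n_+}$. Applying (\ref{mono}) to the path $N/8+t/16$
gives $\sum_{j\ge N/4}h_j(y_j)\le C\tau_N$ for $t\le2N$. Therefore
\[
\sum_{j\ge N/4}\ \sup_{t\le2N}x_j^2\le CN^2\tau_N,\qquad
\sum_j\ \sup_{t\le2N}x_j^2\le CN^2\|y^0\|_{\ell^2}^2 .
\]
The integral $\int_{I_N}\varpi(j-\gamma)\,dt$ is bounded, and is
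$O(e^{-N/2})$ for $j<N/4$. Hence
\begin{equation}\label{disp}
\{x^2\}_N\le CN^2\tau_N,\qquad \{(y^0)^2\}_N\le C\tau_N .
\end{equation}
This proves the bound with $(2,1)$.

It remains to estimate the gaps in case (H). We may assume that
$\sum_N(N^{s_\alpha}\tau_N)^{\theta_\alpha}$ is finite. Let
$\Delta_n=x_{n_-}|x_{n_-}|-x_{n_+}|x_{n_+}|$. It has the sign of $d_n$, and
$d_n^2/2\le|\Delta_n|\le(|x_{n_-}|+|x_{n_+}|)|d_n|$. Thus
\begin{equation}\label{gap}
\tfrac12d_n^2\le2(|x_{n_-}|+|x_{n_+}|)(y_n^\sharp+|y_n^0|)-\Delta_n .
\end{equation}
Summation by parts gives, with $j$ running over half-integers,
\begin{align*}
-\dot\gamma\sum_n\varpi(n-\gamma)\Delta_n
={}&\frac{d}{dt}\sum_j(\cA\varpi)(j-\gamma)x_j|x_j|\\
&-2\sum_j(\cA\varpi)(j-\gamma)|x_j|y_j .
\end{align*}
The differentiated sum vanishes at $t=0$. By (\ref{disp}) it is $O(N\tau_N)$
at some time in each $I_N$, and $N\tau_N\to0$ since $s_\alpha>1$. We multiply
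(\ref{gap}) by $\dot\gamma\varpi(n-\gamma)$, sum, and integrate up to these
times. By (\ref{sharp}) and (\ref{disp}),
\[
\sum_N\{d^2\}_N\le C\sum_N(N^2\tau_N)^{\frac12}
\Big(N^{\frac{\alpha-1}{\alpha+1}}\tau_N^{\frac2{\alpha+1}}\Big)^{\frac12}
=C\sum_N(N^{s_\alpha}\tau_N)^{\theta_\alpha}.
\]
The velocities and initial strains contribute only $C\sum_N\tau_N$.
\end{proof}

\subsection{Modulation}

\begin{proposition}\label{modul}
Suppose that $\varepsilon=\|y^0\|_{\ell^2}+\Omega(y)$ is small. Then
$z=U_{c(t),\gamma(t)}+u(t)$ for $t\ge0$, where $c,\gamma$ are $C^1$,
$c(0)=1$, $\gamma(0)=0$, and
\begin{gather}
|c-1|+|\dot\gamma-1|+|u|_\gamma+H(u)\le C\varepsilon,\label{m1}\\
\int_0^\infty\big(|u|_\gamma^2+\dot c^2+(\dot\gamma-c)^2\big)dt
\le C\Omega(y)^2 .\label{m2}
\end{gather}
As $t\to+\infty$, $c$ and $\dot\gamma$ have a common limit $c_+$,
$|u|_\gamma\to0$, and
\begin{equation}\label{m3}
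H(u)\to H(z(0))-\cE(c_+).
\end{equation}
Finally, use $\sigma=\gamma(t)$ as the time variable. Then $w=u-y$ satisfies
\begin{gather}
w(\sigma)=\int_0^\sigma S(\sigma,\sigma')
(\Pi J\mathsf qy+\mathcal R)(\sigma')\,d\sigma',\label{duh}\\
\|w\|_\sigma\le C\int_0^\sigma e^{-\nu(\sigma-\sigma')}|y|_{\sigma'}\,d\sigma',
\label{wb}
\end{gather}
where $\mathcal R(\sigma)\in\cY(\sigma)$ and
$\|\mathcal R\|_\sigma\le o(1)(\|w\|_\sigma+|y|_\sigma)$, uniformly as
$\varepsilon\to0$.
\end{proposition}

\begin{proof}
Along any path allowed in $\Omega$ we have
$|\frac d{dt}|y|_\gamma^2|\le C|y|_\gamma^2$. Hence
$|y|_\gamma\le C\Omega(y)$ and $|y|_\gamma\to0$. Also
$H(y)\le C\varepsilon^2$.

The difference $z-y$ solves an equation of the form (\ref{le}) with bounded
continuous coefficients and initial value $U_{1,0}$. So it is $C^1$ with
values in $\cX$. By the implicit function theorem we can choose $C^1$
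functions $c,\gamma$ such that $w=z-y-U_{c,\gamma}\in\cY(\gamma)$ and
$w(0)=0$. We continue them as long as
\begin{equation}\label{boot}
|c-1|+\|w\|_\gamma+|y|_\gamma+H(u)\le\varepsilon_1,
\end{equation}
where $\varepsilon_1\ge\varepsilon$ is small. Below, $o(1)$ refers to
$\varepsilon_1\to0$, $U=U_{c,\gamma}$, and $Q,\mathsf q,B_i$ are evaluated at
$\gamma$. We have
\begin{equation}\label{weq}
\dot w=JQw+J\mathsf qy+J\mathcal N
-\dot c\,\partial_cU-(\dot\gamma-c)\partial_\gamma U .
\end{equation}
Here $\mathcal N$ vanishes at half-integer sites, and at integer sites
\[
\mathcal N=w\int_0^1[f'(U+y+xw)-q]\,dx
+y\int_0^1[f'(U+xy)-f'(xy)-q]\,dx .
\]
On each set $\{V\le C\}$ the function $f'$ is H\"older continuous with
exponent $\alpha'=\min(1,\alpha-1)$. Both brackets are $o(1)$ for bounded
$|n-\gamma|$. For large $|n-\gamma|$ the first one is small as well, because
$U$ and $q$ are small and $V(y_n+xw_n)\le\max(H(y),H(u))$ by convexity. The
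second one is bounded by the localized function $CR^{\alpha'}$. Therefore
\[
\|\mathcal N\|_\gamma\le o(1)(\|w\|_\gamma+|y|_\gamma).
\]
Differentiating the orthogonality conditions and using (\ref{adj}) shows that
$\dot w-\dot\gamma JQw\in\cY(\gamma)$. We insert (\ref{weq}) and pair with
$B_1,B_2$, which gives
\begin{equation}\label{par}
|\dot c|+|\dot\gamma-c|\le C|y|_\gamma+o(1)\|w\|_\gamma .
\end{equation}
In particular $\dot\gamma=1+o(1)$, so $\gamma$ extends to a path allowed in
$\Omega$. Next we apply $\Pi(\gamma)$ and divide by $\dot\gamma$. Since
$\Pi\partial_cU$ and $\Pi\partial_\gamma U$ are $O(|c-1|)$, we obtain
(\ref{duh}). Proposition \ref{decay} and Gronwall's lemma give (\ref{wb}).
Hence $\|w\|_\gamma\le C\Omega(y)$, $\|w\|_\gamma\to0$ if the decomposition is
global, and (\ref{m2}) holds.

To control $c$, use $JH'(U)=c\,\partial_\gamma U$ and
$\langle H'(U),\partial_\gamma U\rangle=0$ to compute
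\begin{align*}
\frac d{dt}\big[\cE(c)+\langle u,H'(U)\rangle\big]
={}&-c\langle H'(z)-H'(U)-H''(U)u,\partial_\gamma U\rangle\\
&+\langle u,H''(U)(\dot c\,\partial_cU+(\dot\gamma-c)\partial_\gamma U)\rangle .
\end{align*}
The Taylor remainder of $f$ is at most $CR^{\alpha'-1}u_n^2$. For $\alpha\le2$
this follows by homogeneity from $|f(1+x)-1-\alpha x|\le Cx^2$, and for
$\alpha>2$ from the bound on $f''$. The function
$|R'|R^{\alpha'-1}=|L|R^{\alpha'}$ is localized by Lemma \ref{logc}. So by
(\ref{m2}) the right side has $L^1$ norm $O(\varepsilon^2)$, and
$|c-1|\le C\varepsilon$.

Finally $|h_j(U_j+u_j)-h_j(U_j)-h_j(u_j)|\le CU_j|u_j|$. Conservation of
energy gives
\[
H(u)=H(z(0))-\cE(c)+O(|u|_\gamma)=O(\varepsilon).
\]
Thus the left side of (\ref{boot}) is at most $C\varepsilon$, with $C$
independent of $\varepsilon_1$. Taking $\varepsilon_1=2C\varepsilon$, we see
that the decomposition is global. The limits follow from the last two
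identities and (\ref{par}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
If $s\ge2$, Lemma \ref{back} gives $\Omega(y)\le C\|y^0\|_{X_s}$. If
$s>s_\alpha$, it gives $\Omega(y)\le C\|y^0\|_{X_s}^{\theta_\alpha}$ by
summation of a geometric series. We conclude by Proposition \ref{modul}, since
$H(z-U_{1,\gamma})\le C(H(u)+|c-1|^2)$.
\end{proof}

\section{\label{inst}Instability at and below the threshold}

In this section $s\le s_\alpha$ and $s<2$. We set
$(s_*,\theta)=(s_\alpha,\theta_\alpha)$ if $\alpha<5$, and
$(s_*,\theta)=(2,1)$ if $\alpha\ge5$. We construct backgrounds that saturate
Lemma \ref{back}, and show that the wave loses an energy of order
$\Omega(y)^2$ in crossing them.

\subsection{Periodic backgrounds}

We use separable solutions, which are the nonlinear normal modes of
homogeneous systems \cite{Ro}. Suppose that $a$ is $m$-periodic,
$\max|a_n|=1$, and
\begin{equation}\label{mode}
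f(a_{n+1})-2f(a_n)+f(a_{n-1})=-\omega a_n,\qquad\omega>0 .
\end{equation}
Put $\tilde a_n=(f(a_{n+1})-f(a_n))/\omega$ and let
\[
\ddot\zeta=-\omega|\zeta|^{\alpha-1}\zeta,\qquad
\zeta(0)=0,\quad\dot\zeta(0)=v_*>0 .
\]
Then $r_n=\zeta a_n$, $v_n=\dot\zeta\tilde a_n$ solves (\ref{fpu}), for all
$t$ in case (S) and as long as $\zeta\ge0$ in case (H). We have
$|\dot\zeta|\le v_*$. Since $\tilde a$ has mean zero and
$\tilde a_{n-1}-\tilde a_n=a_n$, we also have
$|\tilde a_n|\le\sum_{k=1}^m|a_k|$.

In case (S), maximize $\sum_{n=1}^m|x_n-x_{n-1}|^{\alpha+1}$ over $m$-periodic
$x$ with $\sum_{n=1}^mx_n^2=1$. After normalization, $a_n=x_n-x_{n-1}$ is a
nonconstant solution of (\ref{mode}).

In case (H), let $\mathcal G$ be the positive Green matrix of minus the
discrete Dirichlet Laplacian on $\{1,\dots,m-1\}$. Apply Brouwer's theorem to
$a\mapsto(\mathcal Ga)^{1/\alpha}$, normalized to have sum $1$. This gives
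$a_1,\dots,a_{m-1}>0$ with sum $1$. Set $a_0=-1$ and extend periodically. Then
(\ref{mode}) holds for $1\le n<m$, and for $n=0$ by summation over a period.
This solution consists of contracting clusters of $m$ beads, separated by
single gaps. The sequence $f(a_n)$ is concave on $[0,m]$. So on the middle
half of this interval $a_n$ is comparable to its maximum, and therefore
\begin{equation}\label{om}
0<a_n\le C/m\quad(1\le n<m),\qquad \omega\le Cm^{-\alpha-1}.
\end{equation}
The second bound follows by testing (\ref{mode}) against $\sin(\pi n/m)$.

The Fourier series of $\kappa$ is analytic and not identically zero, so it has
finitely many zeros on the circle. We can thus fix a prime $m_0$ such that
$\kappa*a\ne0$ for every nonconstant $m_0$-periodic $a$. Given a small $\mu>0$
and an integer $N$, large in terms of $\mu$, we now choose $m$ and $v_*$. The
strain amplitude will be
\[
g=(\mu m/N)^{1/2}.
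\]

\emph{Case (H), $\alpha<5$.} Take $v_*=g/N$ and
$m=\lceil C_1N^{\frac{5-\alpha}{\alpha+3}}\mu^{\frac{\alpha-1}{\alpha+3}}\rceil$.
By (\ref{om}), $\omega g^{\alpha-1}N^2\le CC_1^{-(\alpha+3)/2}$. We fix $C_1$
so large that $v_*t/2\le\zeta(t)\le v_*t$ on $[0,12N]$.

\emph{Both potentials, $\alpha\ge5$.} Take $v_*=g/N$ and $m=m_0$. Then
$\omega g^{\alpha-1}N^2\le C\mu^{(\alpha-1)/2}$, so the same bounds on $\zeta$
hold for small $\mu$.

\emph{Case (S), $\alpha<5$.} Take $m=m_0$ and
$v_*^2=2\omega g^{\alpha+1}/(\alpha+1)$. Then $\zeta$ oscillates between
$\pm g$. Its period is proportional to $(N/\mu)^{(\alpha-1)/4}$, so it tends
to infinity and is $o(N)$.

In all three cases, substitution gives
\begin{equation}\label{cost}
N^{s_*+1}v_*^2\le C\mu^{1/\theta}.
\end{equation}
Moreover $|\tilde a_n|\le C$, and $|\zeta|\le12g$ on $[0,12N]$. As
$N\to\infty$, the quantities $g$, $v_*/g$ and $m/N$ tend to $0$, while
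$g\ge(\mu/N)^{1/2}$.

There is $\kappa_0>0$, independent of $\mu$ and $N$, such that
$|(\kappa*a)_n|\ge\kappa_0$ on some residue class modulo $m$. For $m=m_0$ this
is the choice of $m_0$. In the first case it follows from (\ref{om}), because
$(\kappa*a)_n\to-\kappa_n$ as $m\to\infty$.

Given a path allowed in $\Omega$, define $t_n$ by $\gamma(t_n)=n$. We call $n$
\emph{active} if
\[
4N\le n\le5N,\qquad|(\kappa*a)_n|\ge\kappa_0,\qquad|\zeta(t_n)|\ge g/2 .
\]
There are at least $c_0N/m$ active sites, with $c_0>0$ fixed. In the first two
cases the last condition is automatic, since $2N\le t_n\le10N$. In the third
it holds on a fixed fraction of each period of $\zeta$, and
$\frac12\le t_{n+1}-t_n\le2$.

\subsection{The perturbation}

Let $\varepsilon>0$ be small, let $k$ be a large integer and put
$\mu=\varepsilon^2/k$. Let $N_i=16^iN_0$ for $1\le i\le k$, with $N_0$ large.
For each $N=N_i$ make the choices above and set
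\[
y^0_{n_+}=v_*\tilde a_n\qquad(N\le n\le8N).
\]
All other entries of $y^0$ are zero. By (\ref{cost}),
\[
\|y^0\|_{X_s}^2\le C\mu^{1/\theta}\sum_{i=1}^kN_i^{s-s_*}.
\]
This is arbitrarily small for fixed $\varepsilon$. If $\alpha<5$ we take $k$
large and use $\theta<1$. If $\alpha\ge5$ we take $N_0$ large and use $s<2$.

The block at scale $N$ contributes at most $CNv_*^2\min(1,e^{8N-N'/8})$ to
$\tau_{N'}$. Lemma \ref{back}, (\ref{cost}) and the subadditivity of
$x^\theta$ give
\begin{equation}\label{Om}
\Omega(y)^2\le Ck\mu=C\varepsilon^2 .
\end{equation}
So Proposition \ref{modul} applies, with its small parameter $O(\varepsilon)$.

Inside a block, $y$ stays close to the periodic solution. Indeed, let $d$ be
their difference. Both solutions have small energy at each site, so
$f'\le10^{-4}$ between their strains. For any $j_0$, the norm
\[
\sup_n\max\big(10^{-2}e^{-|n-j_0|}|d_n|,\ e^{-|n_+-j_0|}|d_{n_+}|\big)
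\]
therefore grows at most like $e^{t/25}$. It follows that
\begin{equation}\label{prop}
|d_j(t)|\le Ce^{-N/2}\qquad(2N\le j\le7N,\ 0\le t\le12N).
\end{equation}
At all sites $|d_j(t)|\le C(1+t)$.

\subsection{Energy left behind the wave}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We choose first a large $D$, then $\varepsilon$, then $k$, then $N_0$.

Let $n$ be active in the block at scale $N$. For $3N\le\sigma\le6N$ we have
$t\le12N$, and (\ref{prop}) gives
\[
|y|_\sigma\le Cg,\qquad
|y-\zeta(t_n)a|_\sigma\le Cv_*(1+|\sigma-n|)+Ce^{-N/3}.
\]
By (\ref{wb}), $\|w\|_\sigma\le Cg$ for $7N/2\le\sigma\le6N$. We compare
(\ref{duh}) with the definition of $w[a]$, using Proposition \ref{decay}. For
$n+D\le\sigma\le n+D+1$ we get
\[
\|w(\sigma)-\zeta(t_n)w[a](\sigma)\|_\sigma
\le o(1)g+C(1+D)v_*+Ce^{-\nu N/2},
\]
where $o(1)$ refers to $\varepsilon\to0$. The entry at the site $n_+$ is at
most $e^{D+1}$ times this norm. Also $|y_{n_+}|\le C(v_*+e^{-N/2})$. For large
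$D$, Proposition \ref{wake} gives $|w[a]_{n_+}(\sigma)|\ge3\kappa_0/4$. So if
$\varepsilon$ is small in terms of $D$, and $N_0$ is large,
\begin{equation}\label{kick}
|u_{n_+}|\ge\kappa_0g/4\qquad\text{while }n+D\le\gamma(t)\le n+D+1 .
\end{equation}

Now consider the energy behind the wave,
\[
\mathcal W(t)=\sum_j\big(1-\chi(j-\gamma+D)\big)h_j(u_j),
\qquad 0\le\mathcal W\le H(u).
\]
The perturbation satisfies
\[
\dot u=JH'(u)+J[H'(U+u)-H'(U)-H'(u)]
-\dot c\,\partial_cU-(\dot\gamma-c)\partial_\gamma U .
\]
The bracket vanishes at half-integer sites and is bounded by
$CR^{\alpha'}|u_n|$ at integer sites. The weight in $\mathcal W$ is at most
$e^{-D}e^{\gamma-j}$. Since $H(u)$ is small, the computation leading to
(\ref{mono}) gives
\[
\dot{\mathcal W}\ge\frac1{32}\sum_j\chi'(j-\gamma+D)h_j(u_j)
-Ce^{-D}\big(|u|_\gamma^2+\dot c^2+(\dot\gamma-c)^2\big),
\]
with $C$ independent of $D$. We integrate in time. By (\ref{kick}) each active
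site contributes at least a fixed multiple of $g^2$ to the first term. Each
block thus contributes at least a fixed multiple of $Ng^2/m=\mu$, and there
are $k$ blocks. With (\ref{m2}), (\ref{m3}) and (\ref{Om}) we obtain
\[
H(z(0))-\cE(c_+)\ge(c_2-Ce^{-D})\varepsilon^2,
\]
where $c_2>0$ and $C$ do not depend on $D,\varepsilon,k,N_0$. We require
$Ce^{-D}\le c_2/2$. We then fix $\varepsilon$ and let $\|y^0\|_{X_s}\to0$.
Since $H(z(0))\to\cE(1)$, we eventually have
$\cE(c_+)\le\cE(1)-c_2\varepsilon^2/4$. Hence $\frac12\le c_+\le1-\eta$ with
$\eta>0$ fixed.

It remains to prove (\ref{far}), possibly with a smaller constant. Otherwise,
(\ref{conv}) and compactness would give $c\in[\frac12,1-\eta]$,
$\gamma\in\R$ and $\gamma'\in[-\infty,+\infty]$ such that
\[
c^{\frac{\alpha+1}{\alpha-1}}W(n-\gamma)=W(n-\gamma')\qquad\text{for all }n .
\]
Summed over $n$, the left side is $c^{\frac{\alpha+1}{\alpha-1}}\int F$, and
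the right side is $\int F$ or $0$. This is a contradiction.
\end{proof}

\section{\label{disc}Discussion}

Theorem \ref{main} settles the stability of compression solitary waves in
every space $X_s$, endpoints included, for both potentials and all $\alpha>1$.
Part (i) agrees with the persistence of pulses reported in \cite{JP,Ne}, where
the chain ahead of the pulse is at rest. Part (ii) shows that this persistence
needs a definite decay rate ahead of the pulse, although the linearized
lattice is stable in the sense of Proposition \ref{decay}.

The two potentials share their compression waves, but not their thresholds. As
$\alpha\to1^+$ the threshold tends to $0$ for (S), which is consistent with
the stability of the Gaussian waves of the log-KdV equation \cite{JP,CP}. For
(H) it tends to $1$, because gaps cost no energy.

Our constants are not uniform as $\alpha\to1^+$, and the loss of speed $\eta$
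is small and not explicit. We do not know whether small perturbations can
destroy the wave completely. Repeating the construction of section \ref{inst}
would require control of a wake whose energy is no longer small. The long-time
behaviour of large data, such as the impact problem simulated in \cite{JP}, is
also outside the scope of our method.

\end{document}
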